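\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\jj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\pp}{\mathsf p}
\newcommand{\ee}{\mathsf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sums of solitary water waves]{Stability of the sum of $N$ solitary water waves with surface tension in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
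We consider the full two-dimensional water wave problem in finite depth with Bond number larger than $1/3$. We prove that a well-ordered sum of any number of small solitary waves, with arbitrary distinct speeds of either sign, is conditionally stable in the energy space. The only a priori condition is a weak H\"older bound on the slope of the surface. The proof follows the energy method of Martel, Merle and Tsai. Its main ingredient is a monotonicity formula for the localized momentum of the fluid, corrected by a Fourier multiplier.
\end{abstract}

\maketitle

\section{Introduction}

We study a layer of inviscid irrotational fluid under gravity and surface tension. With depth and gravity normalized to one, the fluid fills $\{-1<y<\eta(t,x)\}$, and its motion is governed by the water wave system
\begin{equation}\label{WW}
\left\{\begin{aligned}
\eta_t&=G(\eta)\xi,\\
\xi_t&=-\eta+\beta\,\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}-\frac12\xi_x^2+\frac{(G(\eta)\xi+\eta_x\xi_x)^2}{2(1+\eta_x^2)} .
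\end{aligned}\right.
\end{equation}
Here $x\in\R$, and $\beta>0$ is the Bond number. The velocity potential $\phi$ is harmonic in the fluid, with $\phi_y=0$ on the bottom and $\phi=\xi$ on the surface, and $G(\eta)\xi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. The energy and the momentum
\[
H=\int\Big[\frac12\xi G(\eta)\xi+\frac12\eta^2+\beta\big(\sqrt{1+\eta_x^2}-1\big)\Big]dx,\qquad P=\int\eta\,\xi_x\,dx
\]
are conserved, and \eqref{WW} has the Hamiltonian form $\eta_t=\delta H/\delta\xi$, $\xi_t=-\delta H/\delta\eta$ \cite{Z}. The energy space is normed by
\[
\|(\eta,\xi)\|_{\cX}=\|\eta\|_{H^1}+\|\xi_x\|_{H^{-1/2}} .
\]
By a solution on $[0,T)$, $T\le\infty$, we mean one with $(\eta,\xi_x)\in C([0,T);H^4\times H^{5/2})$ and $\inf_x(1+\eta)>0$. See \cite{ABZ,La} for the local theory. No constant below depends on these higher norms.

Linear waves have the frequency $\Omega(k)=\sqrt{(1+\beta k^2)k\tanh k}$. We denote their least group velocity by
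\[
c_*=\inf_{k>0}\Omega'(k).
\]
It is positive, and it equals $1$ when $\beta\ge1/3$ (Appendix A).

A \emph{solitary wave} is a nonzero smooth solution $(\eta_c,\xi_c)(x-ct)$ whose elevation and velocity field decay exponentially in $x$, together with their derivatives. For strong surface tension such waves were constructed by Amick and Kirchg\"assner, and their variational structure was determined by Mielke (see also \cite{RT}).

\begin{theorem}[\cite{AK,Mi}]\label{thm:single}
Let $\beta>1/3$. There is $c_\beta\in(0,1)$ such that, for $c_\beta<|c|<1$, system \eqref{WW} has a solitary wave $(\eta_c,\xi_c)$ of amplitude $O(1-|c|)$, depending smoothly on $c$, with the following properties.
\begin{enumerate}
\item $\frac{d}{dc}P(\eta_c,\xi_c)<0$.
\item Let $\mathcal A_c$ be the Hessian at $\eta_c$ of $\eta\mapsto\min_\xi(H-cP)$. The self-adjoint operator on $H^1(\R)$ representing $\mathcal A_c$ has one simple negative eigenvalue, its kernel is spanned by $\eta_c'$, and the rest of its spectrum is positive and bounded away from zero.
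\end{enumerate}
\end{theorem}

From this Mielke deduced that each of these waves is \emph{conditionally} stable: a nearby solution remains close to its orbit in $\cX$ as long as a stronger norm stays bounded. Results of the same conditional kind were obtained by Buffoni \cite{Bu}, Groves and Wahl\'en \cite{GW}, and Varholm, Wahl\'en and Walsh \cite{VWW}. They all concern one wave. For several waves, Ming, Rousset and Tzvetkov \cite{MRT} constructed special solutions of \eqref{WW} that converge to a sum of solitary waves as $t\to+\infty$. To our knowledge, the stability of such a sum has remained open.

For semilinear models this question is well understood. Martel, Merle and Tsai treated the generalized KdV equations \cite{MMT1} and some Schr\"odinger equations \cite{MMT2}. Their method was carried over to chains of dark solitons by B\'ethuel, Gravejat and Smets \cite{BGS}, and to derivative Schr\"odinger equations by Le Coz and Wu \cite{LW}, Miao, Tang and Xu \cite{MTX}, and Tang and Xu \cite{TX}. We take the scheme of \cite{TX} as our starting point. One localizes conserved quantities along lines running between the waves, proves that they are almost monotone, and combines them with the energy into a localized action. Varying the combination then controls the parameters of the waves.

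Three things stand in the way for \eqref{WW}. There is no conserved $L^2$ norm. The flux of the momentum does not control the kinetic energy at high frequency, and in a moving frame it has no sign. Finally, the system is nonlocal and quasilinear, so that the error terms cannot be estimated in the energy space in the usual way.

Write $[f]_\alpha=\sup_{x\ne x'}|f(x)-f(x')|/|x-x'|^\alpha$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\beta>1/3$, $0<\alpha\le1$, $N\ge2$, and let $c_1<\dots<c_N$ satisfy $c_\beta<|c_k|<1$. Denote by $(\eta_k,\xi_k)$ the corresponding solitary waves, and fix $\sigma_k\in(c_k,c_{k+1})$. There exist $C_0,\gamma,\delta_0>0$ with the following property. Let $(\eta,\xi)$ be a solution on $[0,T)$ such that
\[
\Big\|(\eta,\xi)(0)-\sum_{k=1}^N(\eta_k,\xi_k)(\cdot-x_k^0)\Big\|_{\cX}\le\delta,\qquad x^0_{k+1}-x_k^0\ge L>0 .
\]
Put $\varrho=\delta+e^{-\gamma L}$, and assume that
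\begin{equation}\label{cond}
\varrho^{2\alpha}\Big(1+\sup_{0\le t<T}[\eta_x(t)]_\alpha\Big)\le\delta_0 .
\end{equation}
Then there are $C^1$ functions $x_1,\dots,x_N$ such that, for all $t\in[0,T)$,
\begin{equation}\label{concl}
\Big\|(\eta,\xi)(t)-\sum_{k=1}^N(\eta_k,\xi_k)(\cdot-x_k(t))\Big\|_{\cX}+\sum_{k=1}^N|\dot x_k(t)-c_k|\le C_0\varrho .
\end{equation}
Moreover, along each line $m_k(t)=\frac12(x_k^0+x_{k+1}^0)+\sigma_kt$,
\begin{equation}\label{decay}
\int_0^T\!\!\int_{|x-m_k(t)|\le1}\Big(\eta^2+\eta_x^2+\int_{-1}^\eta|\nabla\phi|^2dy\Big)dx\,dt\le C_0\varrho^2 .
\end{equation}
\end{theorem}

The smallness of the waves is used only through Theorem \ref{thm:single}. We shall in fact prove a more general statement.

\begin{theorem}\label{thm:gen}
Let $\beta>0$. The conclusion of Theorem \ref{thm:main} holds for any solitary waves, of any amplitude, whose speeds $c_1<\dots<c_N$ and separating speeds $\sigma_k\in(c_k,c_{k+1})$ satisfy:
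\begin{enumerate}
\item[$(a)$] Energetic stability: each wave has the coercivity property \eqref{S}.
\item[$(b)$] Slow lines: $|\sigma_k|<c_*$ for $k=1,\dots,N-1$.
\end{enumerate}
\end{theorem}

For the waves of Theorem \ref{thm:main}, $(a)$ is Proposition \ref{prop:coer}, and $(b)$ holds because $c_*=1$.

\begin{remark}
\begin{enumerate}
\item \emph{The condition \eqref{cond}.} It holds for small $\delta$ and large $L$ as soon as $\eta$ stays in a bounded set of $H^s$, $s>3/2$. No bound on the velocity is required, and the H\"older norm may grow as $\varrho\to0$. With $\alpha=1$, a solution can leave the neighborhood \eqref{concl} only if $\|\eta_{xx}\|_{L^\infty}$ reaches the size $\varrho^{-2}$.

\item \emph{The speeds.} In Theorem \ref{thm:main} they only have to be distinct and ordered. The waves may travel in either direction, and no analogue of the relative speed conditions of \cite{MMT2,LW,TX} is needed. Applied from a large initial time, the theorem gives the conditional stability of the solutions of \cite{MRT}.

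\item \emph{What is not proved.} Like the results for one wave, ours is conditional: we do not prove that solutions are global or that they satisfy \eqref{cond}. We do not prove asymptotic stability. For $\beta\le1/3$ we do not verify $(a)$.

\item \emph{Related ideas.} The local conservation law for the momentum is due to Benjamin and Olver \cite{BO}. Alazard, Ifrim and Tataru \cite{AIT1,AIT2} used it to prove Morawetz inequalities for small solutions with zero or weak surface tension. Lower order corrections of a virial functional are classical, see \cite{KMPP} for Boussinesq systems. That radiation faster than the solitons makes the localized momentum monotone is the mechanism of \cite{BGS}.
\end{enumerate}
\end{remark}

The paper is arranged as follows. In Section \ref{sec:pre} we rewrite the energy and the momentum as local functionals on a strip, and state the coercivity property. Section \ref{sec:mod} contains the modulation analysis, and Section \ref{sec:mono} the monotonicity formula. Theorem \ref{thm:gen} is proved in Section \ref{sec:proof}. Appendix A deals with the group velocity, and Appendix B with the expansion of the localized action.

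\section{Preliminary results}\label{sec:pre}

Let $S=\R\times(0,1)$. We denote by $X$ the space of pairs $U=(\eta,\Phi)$, where $\eta\in H^1(\R)$ and $\Phi$ is a function on $S$, taken modulo constants, with $\nabla\Phi\in L^2(S)$. We set
\[
\jj U=(\eta,\eta_x,\Phi_x,\Phi_z),\qquad \|U\|=\|\jj U\|_{L^2(S)} .
\]
Norms of functions without a subscript are $L^2$ norms, and the Fourier transform in $x$ is unitary.

The \emph{lift} of a state $(\eta,\xi)$ is $U=(\eta,\Phi)$ with $\Phi(x,z)=\phi(x,z(1+\eta(x))-1)$. Define
\[
A_\eta=\begin{pmatrix}1+\eta&-z\eta_x\\-z\eta_x&\dfrac{1+z^2\eta_x^2}{1+\eta}\end{pmatrix},\qquad \pp(\jj U)=\eta\Phi_x-z\eta_x\Phi_z,
\]
\[
\cL(\jj U)=\frac12A_\eta\nabla\Phi\cdot\nabla\Phi+\frac12\eta^2+\beta\big(\sqrt{1+\eta_x^2}-1\big),
\]
and $\cE(U)=\int_S\cL(\jj U)$, $\cP(U)=\int_S\pp(\jj U)$. The dependence on $z$ is left implicit. We work under bounds of the form
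\begin{equation}\label{hM}
1+\eta\ge h>0,\qquad \nu:=|\eta|+|\eta_x|\le M .
\end{equation}
Then $A_\eta$ is uniformly positive and $|A_\eta-I|\le C\nu$.

The lift minimizes $\cE(\eta,\cdot)$ among the functions with trace $\xi$ at $z=1$, and the minimum is $H(\eta,\xi)$. Integrating $\partial_z(zb\eta\Phi_x)$ over $S$ gives, for $b\in W^{1,\infty}(\R)$,
\begin{equation}\label{bulkP}
\int_\R b\,\eta\,\xi_x=\int_S\big(b\,\pp(\jj U)-z\,b_x\eta\,\Phi_z\big).
\end{equation}
In particular $P=\cP(U)$. The derivative of a minimum with respect to a parameter is the partial derivative at the minimizer. Hamilton's equations therefore read
\begin{equation}\label{weak}
\int_\R\eta_t\,\Psi(\cdot,1)=\int_SA_\eta\nabla\Phi\cdot\nabla\Psi,\qquad \int_\R\xi_t\,\zeta=-\partial_\eta\cE(U)[\zeta],
\end{equation}
for all $\Psi\in H^1(S)$ and $\zeta\in H^2(\R)$. For our solutions $U\in C([0,T);X)$, and $\nabla\Phi\in H^1(S)$ by elliptic regularity.

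We call $\Psi$ \emph{flat harmonic} if $\Delta\Psi=0$ in $S$ and $\Psi_z(\cdot,0)=0$. If $\psi$ is its trace at $z=1$, then $\widehat\Psi=\widehat\psi\cosh(kz)/\cosh k$, and
\begin{equation}\label{trace}
\|\nabla\Psi\|^2=\int k\tanh k\,|\widehat\psi|^2dk\simeq\|\psi_x\|_{H^{-1/2}}^2 .
\end{equation}
Any other function with the same trace has a larger Dirichlet integral.

The potential does not decay, so it cannot be cut off directly. The next lemma replaces a cut-off.

\begin{lemma}\label{lem:loc}
Let $\chi(x)>0$ be bounded, with $|\chi'|\le\chi/\ell$. For each $U=(\eta,\Phi)\in X$ there is $U^\chi=(\chi\eta,\Phi^\chi)\in X$ such that
\[
\|\jj U^\chi-\chi\,\jj U\|\le C\ell^{-1}\|\chi\,\jj U\| .
\]
\end{lemma}

\begin{proof}
Put $\bar\Phi=\int_0^1\Phi\,dz$ and $\Phi^\chi=\int_0^x\chi\bar\Phi_x+\chi(\Phi-\bar\Phi)$. Then $\jj U^\chi-\chi\,\jj U=(0,\chi'\eta,\chi'(\Phi-\bar\Phi),0)$. Apply Poincar\'e's inequality in $z$.
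\end{proof}

Let $Q=(\eta_c,\Phi_c)$ be the lift of a solitary wave of speed $c$. By \eqref{weak} and the density of $H^2(\R)\times H^1(S)$ in $X$,
\begin{equation}\label{crit}
\int_SD(\cL-c\pp)(\jj Q)\,\jj V=0\qquad\text{for all }V\in X .
\end{equation}
Since $\jj Q$ is bounded, the second variation
\[
\cQ_c(V)=\int_SD^2(\cL-c\pp)(\jj Q)(\jj V,\jj V)
\]
is a bounded form on $X$. The coercivity property in Theorem \ref{thm:gen} is the existence of $\kappa_0>0$ such that, for all $V=(\zeta,\Psi)\in X$,
\begin{equation}\label{S}
\cQ_c(V)\ge\kappa_0\|V\|^2-\frac1{\kappa_0}\Big[\big(\cP'(Q)V\big)^2+\Big(\int\zeta\,\eta_c'\Big)^2\Big].
\end{equation}

\begin{proposition}[Coercivity of the second variation]\label{prop:coer}
The waves of Theorem \ref{thm:single} satisfy \eqref{S}.
\end{proposition}

\begin{proof}
We argue as in \cite{GSS,Mi}. For fixed $\zeta$, the form $\cQ_c(\zeta,\cdot)$ has a unique minimizer $\Psi_\zeta$, which depends linearly and continuously on $\zeta\in H^1$. Since $\min_\xi(H-cP)=\min_\Phi(\cE-c\cP)$, the minimum equals $\mathcal A_c(\zeta)$. Thus
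\[
\cQ_c(\zeta,\Psi)=\mathcal A_c(\zeta)+\int_SA_{\eta_c}\nabla(\Psi-\Psi_\zeta)\cdot\nabla(\Psi-\Psi_\zeta).
\]
So $\cQ_c$ has one negative direction, the kernel $\R\,\partial_xQ$, and a spectral gap. Differentiating \eqref{crit} in $c$ gives $\cQ_c(\partial_cQ,V)=\cP'(Q)V$, and hence $\cQ_c(\partial_cQ)=\frac{d}{dc}P<0$.

A form of this type is coercive, modulo its kernel, on the $\cQ_c$-orthogonal complement of any negative vector. For $\partial_cQ$ this complement is $\{\cP'(Q)V=0\}$. The functional $\int\zeta\eta_c'$ does not vanish on the kernel. Therefore $\cQ_c$ is coercive on the subspace where both functionals vanish. The distance from any $V$ to this subspace is controlled by the two functionals, and \eqref{S} follows from Cauchy's inequality.
\end{proof}

\section{Modulation analysis}\label{sec:mod}

Fix waves as in Theorem \ref{thm:gen}, with lifts $Q_k$. Choose $\mu>0$ so small that $\jj Q_k$ and its first two $x$-derivatives are $O(e^{-\mu|x|})$, and that \eqref{kernel} below holds. For $\mathbf x\in\R^N$ we write
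\[
R_k=Q_k(\cdot-x_k),\qquad R=\sum_kR_k=(\eta_R,\Phi_R),\qquad \eps=U-R=(\zeta,\Psi),
\]
and $\operatorname{gap}(\mathbf x)=\min_k(x_{k+1}-x_k)$. When $\mathbf x$ is given, $\eta_k$ and $\Phi_k$ denote the components of $R_k$. For $j\ne k$,
\begin{equation}\label{inter}
\big\|\,|\jj R_j|\,|\jj R_k|\,\big\|_{L^1\cap L^2}\le Ce^{-\mu|x_j-x_k|/2}.
\end{equation}
We fix $h$ and $M$ such that \eqref{hM} holds for each $\eta_k$, and for every $\eta$ with $\|\eta-\eta_R\|_{W^{1,\infty}}\le h$ when $\operatorname{gap}(\mathbf x)$ is large. The translations will be determined by
\begin{equation}\label{orth}
F_k(\mathbf x):=\int\zeta\,\eta_k'=0,\qquad k=1,\dots,N .
\end{equation}
Note that
\begin{equation}\label{jac}
\partial_{x_j}F_k=\delta_{jk}\|\eta_k'\|^2+O\big(\|\zeta\|+e^{-\mu\operatorname{gap}(\mathbf x)/2}\big).
\end{equation}

\begin{lemma}[Static version]\label{lem:mod1}
Let $U$ be the lift of a state $(\eta,\xi)$ satisfying \eqref{hM}. Suppose that this state is $\delta$-close in $\cX$ to the sum of the waves centered at $\mathbf x^0$, and that $\operatorname{gap}(\mathbf x^0)\ge L$. If $\delta$ and $1/L$ are small, there is $\mathbf x$ satisfying \eqref{orth}, with
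\[
|\mathbf x-\mathbf x^0|\le C\delta,\qquad \|\eps\|\le C(\delta+e^{-\mu L/2}).
\]
\end{lemma}

\begin{proof}
Since $F(\mathbf x^0)=O(\delta)$, the existence of $\mathbf x$ follows from \eqref{jac} and the inverse function theorem. The state is then $C\delta$-close in $\cX$ to the sum centered at $\mathbf x$.

Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ is flat harmonic and $\Psi_2(\cdot,1)=0$. By \eqref{trace}, $\|\nabla\Psi_1\|\le C\delta$. Both $\Phi$ and the $\Phi_k$ solve their elliptic equations, so testing with $\Psi_2$ gives
\[
\int_SA_\eta\nabla\Psi_2\cdot\nabla\Psi_2=-\int_S\Big(A_\eta\nabla\Psi_1+\sum_k(A_\eta-A_{\eta_k})\nabla\Phi_k\Big)\cdot\nabla\Psi_2 .
\]
As $\nabla\Phi_k$ is bounded, \eqref{inter} shows that the bracket has $L^2$ norm at most $C(\delta+e^{-\mu L/2})$.
\end{proof}

\begin{lemma}[Dynamic version]\label{lem:mod2}
Let $U(t)$ be the lift of a solution. Suppose that \eqref{hM} and \eqref{orth} hold at a time $t_0$, with $\|\eps\|$ and $1/\operatorname{gap}(\mathbf x)$ small. Then $\mathbf x$ extends uniquely to a $C^1$ function satisfying \eqref{orth} near $t_0$, and at $t_0$
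\begin{equation}\label{xdot}
|\dot x_k-c_k|\le C\big(\|\eps\|+e^{-\mu\operatorname{gap}(\mathbf x)/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
The extension exists by \eqref{jac} and the implicit function theorem. Differentiating \eqref{orth} gives $\sum_j\dot x_j\,\partial_{x_j}F_k=-\int\eta_t\,\eta_k'$. We use $\eta_k'(x)$ as test function in \eqref{weak}, both for $U$ and for the $k$-th solitary wave. Since
\[
|A_\eta\nabla\Phi-A_{\eta_k}\nabla\Phi_k|\le C|\jj(U-R_k)|,
\]
we obtain $\int\eta_t\eta_k'=-c_k\|\eta_k'\|^2+O(\|\eps\|+e^{-\mu\operatorname{gap}(\mathbf x)/2})$. With \eqref{jac}, this proves \eqref{xdot}.
\end{proof}

\section{Monotonicity formula}\label{sec:mono}

This section concerns an arbitrary solution satisfying \eqref{hM}. It need not be close to solitary waves. Fix $\sigma$ with $|\sigma|<c_*$. For $m^0\in\R$ and $\ell\ge\max(1,4/\mu)$, put
\[
\varphi(s)=\frac2\pi\arctan e^s,\qquad b(t,x)=\varphi\Big(\frac{x-m^0-\sigma t}{\ell}\Big),\qquad w=b_x,\qquad\chi=\sqrt w .
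\]
Since $\varphi'=1/(\pi\cosh)$, we have
\begin{equation}\label{weight}
0<w\le\ell^{-1},\qquad |w_x|\le\ell^{-1}w,\qquad w(x')\le e^{|x-x'|/\ell}w(x).
\end{equation}
The constants in this section may depend on $\beta,\sigma,\mu,h,M$, but not on $\ell$ or $m^0$.

\subsection{The corrected momentum}
Define
\[
n_1(k)=\frac{1+3\beta k^2}{1+\beta k^2},\qquad n_2(k)=\frac{2k}{\sinh2k},\qquad\theta(k)=\frac{n_1(k)-n_2(k)}4 .
\]
As we shall see, $n_1$ and $n_2$ are the factors with which the potential and the kinetic energy enter the flux of momentum. The role of $\theta$ is to make these two factors equal. We also write $\theta$ for the Fourier multiplier in $x$ with this symbol. From
\[
\theta(k)=\frac34-\frac1{2(1+\beta k^2)}-\frac{k}{2\sinh2k},\qquad\theta(0)=0,
\]
we see that
\begin{equation}\label{kernel}
\theta f=\tfrac34f-K*f=K_1*f_x,\qquad|K(x)|+|K_1(x)|\le Ce^{-\mu|x|},
\end{equation}
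for some $\mu>0$, where $K_1=\frac34\mathbf 1_{x>0}-\int_{-\infty}^xK$. The second expression defines $\theta\xi$ and $\theta\Phi$. By \eqref{weight}, \eqref{kernel} and Young's inequality,
\begin{equation}\label{comm}
\|\chi\,\theta f\|\le C\min\big(\|\chi f\|,\|\chi f_x\|\big),\qquad\|\chi\,\theta f-\theta(\chi f)\|\le C\ell^{-1}\|\chi f\| .
\end{equation}
For the last bound we used $|\chi(x)/\chi(x')-1|\le\ell^{-1}|x-x'|e^{|x-x'|/\ell}$.

We now introduce
\[
\cJ(t)=\int_\R b\,\eta\,\xi_x+\int_\R w\,\eta\,\theta\xi,
\]
together with
\[
D=\int_Sw\,|\jj U|^2,\qquad\cN=\int_Sw\,\nu^*|\jj U|^2,\qquad\nu^*(x)=\sup_{x'}e^{-\mu|x-x'|/2}\nu(x').
\]
The trace inequality in $z$ and \eqref{comm} give
\begin{equation}\label{thetaxi}
\|\chi\,\theta\xi\|\le C\big(\|\chi\,\theta\Phi\|+\|\chi\,\theta\Phi_z\|\big)\le C\sqrt D .
\end{equation}
With \eqref{bulkP}, this yields
\begin{equation}\label{JI}
\Big|\cJ-\int_Sb\,\pp(\jj U)\Big|\le CD .
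\end{equation}

\begin{lemma}\label{lem:id}
We have
\begin{align*}
\frac{d\cJ}{dt}={}&\int_Sw\big(\eta_x\cL_{\eta_x}+\Phi_x\cL_{\Phi_x}-\cL\big)+\int_SA_\eta\nabla\Phi\cdot\nabla(w\,\theta\Phi)\\
&+\partial_\eta\cE(U)\big[w\eta-\theta(w\eta)\big]-\sigma\int_\R\big(w\,\eta\,\xi_x+w_x\eta\,\theta\xi\big).
\end{align*}
\end{lemma}

\begin{proof}
The last integral comes from $b_t=-\sigma w$. The remaining part of the derivative is
\[
\int\eta_t\,(b\xi_x+w\,\theta\xi)-\int\xi_t\,\big(b\eta_x+w\eta-\theta(w\eta)\big).
\]
We apply \eqref{weak} with $\Psi=b\Phi_x+w\,\theta\Phi$ and $\zeta=b\eta_x+w\eta-\theta(w\eta)$. The terms containing $b$ add up to $\int_SD\cL(\jj U)\,\jj(b\,\partial_xU)$. Now
\[
\jj(b\,\partial_xU)=b\,\partial_x\jj U+w\,(0,\eta_x,\Phi_x,0),
\]
and $\int_Sb\,\partial_x[\cL(\jj U)]=-\int_Sw\,\cL(\jj U)$. This gives the first integral.
\end{proof}

\subsection{Positivity of the flux}
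For $V=(\zeta,\Psi)\in X$, consider the constant coefficient form
\begin{align*}
\cB(\jj V)=\int_S\Big[&\tfrac12(\Psi_x^2-\Psi_z^2)+\nabla\Psi\cdot\theta\nabla\Psi\\
&+\tfrac12\zeta^2+\tfrac32\beta\zeta_x^2-\zeta\,\theta\zeta-\beta\zeta_x\,\theta\zeta_x-\sigma\,\pp(\jj V)\Big].
\end{align*}
As a function of the four components of $\jj V$, it is a bounded form on $L^2(S)^4$.

\begin{lemma}\label{lem:flat}
If $\Psi$ is flat harmonic, then $\cB(\jj V)\ge\frac14\min(1,\beta)\big(1-|\sigma|/c_*\big)\|V\|^2$.
\end{lemma}

\begin{proof}
Let $\psi$ be the trace of $\Psi$. For each $k$,
\[
\int_0^1\big(k^2|\widehat\Psi|^2-|\widehat\Psi_z|^2\big)dz=\frac{k^2|\widehat\psi|^2}{\cosh^2k}=n_2\,k\tanh k\,|\widehat\psi|^2 .
\]
Put $a=\frac12(n_1+n_2)$, so that $n_1-2\theta=n_2+2\theta=a$. Put also $e=(1+\beta k^2)|\widehat\zeta|^2+k\tanh k\,|\widehat\psi|^2$. By \eqref{bulkP} and \eqref{trace},
\[
\cB(\jj V)=\frac12\int a\,e\,dk-\sigma\int\zeta\,\psi_x\,dx .
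\]
We have $|k\,\widehat\zeta\,\widehat\psi|\le|k|e/(2\Omega)$, and $a=k\Omega'/\Omega\ge\frac12$ by Appendix A. Hence
\[
\cB(\jj V)\ge\frac12\int a\Big(1-\frac{|\sigma|}{\Omega'(|k|)}\Big)e\,dk\ge\frac14\Big(1-\frac{|\sigma|}{c_*}\Big)\int e\,dk .
\]
Finally $\int e\,dk\ge\min(1,\beta)\|V\|^2$.
\end{proof}

\begin{proposition}\label{prop:mono}
There are $\ell_0,\kappa,C>0$ such that, for $\ell\ge\ell_0$,
\[
\frac{d\cJ}{dt}\ge\kappa D-C\cN .
\]
\end{proposition}

\begin{proof}
Note that $\cN\le MD$ and $\|\chi\,\nu\,\jj U\|^2\le M\cN$.

\emph{Step 1. Reduction to the quadratic part.} We go through the terms of Lemma \ref{lem:id}. First, pointwise,
\[
\eta_x\cL_{\eta_x}+\Phi_x\cL_{\Phi_x}-\cL=\tfrac12\big(\Phi_x^2-\Phi_z^2+\beta\eta_x^2-\eta^2\big)+O(\nu|\jj U|^2).
\]
Second, \eqref{comm} gives $\|\chi^{-1}\nabla(w\,\theta\Phi)\|\le C\sqrt D$, and so
\[
\int_SA_\eta\nabla\Phi\cdot\nabla(w\,\theta\Phi)=\int_Sw\,\nabla\Phi\cdot\theta\nabla\Phi+O\big(\ell^{-1}D+\sqrt{\cN D}\big).
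\]
Third, for any $\zeta$,
\[
\partial_\eta\cE(U)[\zeta]=\int(\eta\zeta+\beta\eta_x\zeta_x)+O\Big(\int_S(|\zeta|+|\zeta_x|)\,|\jj U|^2\Big).
\]
Take $\zeta=w\eta-\theta(w\eta)$. From \eqref{weight}, \eqref{kernel} and $1/\ell\le\mu/4$,
\[
|\zeta(x)|+|\zeta_x(x)|\le Cw\nu(x)+C\int e^{-\mu|x-x'|}w(x')\nu(x')\,dx'\le Cw(x)\nu^*(x).
\]
Since $\theta$ is symmetric, the third term equals
\[
\int w\big(\eta^2-\eta\,\theta\eta+\beta\eta_x^2-\beta\eta_x\,\theta\eta_x\big)+O(\ell^{-1}D+\cN).
\]
By \eqref{bulkP} and \eqref{thetaxi}, the fourth term is $-\sigma\int_Sw\,\pp(\jj U)+O(\ell^{-1}D)$. We add these expressions, write $w=\chi^2$, and commute one factor $\chi$ with $\theta$ by \eqref{comm}. The result is
\begin{equation}\label{step1}
\frac{d\cJ}{dt}=\cB(\chi\,\jj U)+O\big(\ell^{-1}D+\sqrt{\cN D}\big).
\end{equation}

\emph{Step 2. The localized potential is almost flat harmonic.} Let $U^\chi$ be given by Lemma \ref{lem:loc}. Write $\Phi^\chi=\Phi^0+\Psi$, where $\Phi^0$ is flat harmonic and $\Psi(\cdot,1)=0$. The two parts are orthogonal for the Dirichlet integral, and $\|\Psi\|\le C\|\nabla\Psi\|$. Thus
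\[
\|\nabla\Psi\|^2=\int_S\nabla\Phi^\chi\cdot\nabla\Psi=\int_S\nabla\Phi\cdot\nabla(\chi\Psi)+O\big(\ell^{-1}\sqrt D\,\|\nabla\Psi\|\big).
\]
Since $\chi\Psi$ vanishes at $z=1$, \eqref{weak} gives
\[
\int_S\nabla\Phi\cdot\nabla(\chi\Psi)=\int_S(I-A_\eta)\nabla\Phi\cdot\nabla(\chi\Psi)=O\big(\sqrt{\cN}\,\|\nabla\Psi\|\big).
\]
So $U^0=(\chi\eta,\Phi^0)$ satisfies
\begin{equation}\label{step2}
\|\jj U^0-\chi\,\jj U\|\le C\big(\ell^{-1}\sqrt D+\sqrt{\cN}\big).
\end{equation}

\emph{Step 3. Conclusion.} By \eqref{step2}, we may replace $\chi\,\jj U$ by $\jj U^0$ in \eqref{step1}, and $\|U^0\|^2\ge\frac12D-C(\ell^{-2}D+\cN)$. Lemma \ref{lem:flat} then gives, for some $\kappa>0$,
\[
\frac{d\cJ}{dt}\ge3\kappa D-C\ell^{-1}D-C\sqrt{\cN D}.
\]
Take $\ell_0\ge C/\kappa$ and apply Cauchy's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:proof}

We choose the parameters in the following order: $\ell$ large, $\gamma=1/(8\ell)$, $A_0$ large, and $\delta_0$ small. Constants written $C$ are independent of these parameters, while $C_\ell$ may depend on $\ell$. By \eqref{cond}, taking $\delta_0$ small makes $\delta$, $1/L$ and $A_0\varrho$ as small as we wish. We use the interpolation inequality
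\begin{equation}\label{interp}
\|f\|_{L^\infty}^{1+2\alpha}\le C\|f\|^{2\alpha}[f]_\alpha .
\end{equation}

\emph{Step 1. Decomposition of the solution.} By \eqref{cond} and \eqref{interp}, the initial surface is close to the sum of the waves in $W^{1,\infty}$, so it satisfies \eqref{hM}. Lemma \ref{lem:mod1} provides $\mathbf x(0)$ such that $|\mathbf x(0)-\mathbf x^0|\le1$ and
\begin{equation}\label{init}
\|\eps(0)\|\le C\varrho .
\end{equation}
Let $T^*$ be the supremum of the times $t<T$ such that $\mathbf x$ extends to a $C^1$ function on $[0,t]$ satisfying \eqref{orth} and
\begin{equation}\label{boot}
\|\eps\|\le A_0\varrho,\qquad\operatorname{gap}(\mathbf x)\ge L/2 .
\end{equation}
For large $A_0$ we have $T^*>0$, by Lemma \ref{lem:mod2}. From now on $0\le t<T^*$. Put
\[
\bar\eps=\sup_{[0,T^*)}\|\eps\|,\qquad r=\sup_{[0,T^*)}\|\zeta\|_{W^{1,\infty}} .
\]
By \eqref{cond}, \eqref{interp} and \eqref{boot},
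\begin{equation}\label{r}
r\le CA_0\varrho+C(A_0^{2\alpha}\delta_0)^{1/(1+2\alpha)} .
\end{equation}
This is small, so \eqref{hM} holds on $[0,T^*)$.

Let $g=\min_k\min(\sigma_k-c_k,\,c_{k+1}-\sigma_k)>0$. By \eqref{xdot}, $|\dot x_k-c_k|\le g/2$. Therefore $\operatorname{gap}(\mathbf x)\ge L-2$, and
\begin{equation}\label{sep}
x_k(t)+d(t)\le m_k(t)\le x_{k+1}(t)-d(t),\qquad d(t)=\frac L4+\frac{gt}2 .
\end{equation}
We write $\ee(t)=e^{-d(t)/\ell}$. Note that $\ee\le\varrho^2$ and $\int_0^\infty\ee\,dt\le C_\ell\varrho^2$.

For $1\le k\le N-1$, let $b_k,w_k,\cJ_k,D_k,\cN_k$ be the objects of Section \ref{sec:mono} attached to the line $m_k(t)$. With $b_0=1$ and $b_N=0$, put $\phi_k=b_{k-1}-b_k$ for $1\le k\le N$. Then $\phi_k>0$ and $\sum_k\phi_k=1$. Each $\phi_k$ is an integral of translates of $\ell^{-1}\varphi'(\cdot/\ell)$, so $|\partial_x\phi_k|\le\phi_k/\ell$. From \eqref{sep} and $1/\ell\le\mu/4$, for all $i$, $k$ and $j\ne k$,
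\begin{equation}\label{tails}
(w_i+\phi_j)\,e^{-\mu|x-x_k|/2}\le C\ee .
\end{equation}

\emph{Step 2. Almost monotonicity of the localized action.} We have $\nu^*\le2r+C\sum_je^{-\mu|x-x_j|/2}$ and $\|U\|\le C$. By \eqref{tails},
\[
\cN_k\le2rD_k+C\ee,\qquad D_k\le C\ell^{-1}\|\eps\|^2+C\ee .
\]
For small $r$, Proposition \ref{prop:mono} gives $\frac d{dt}\cJ_k\ge\frac\kappa2D_k-C\ee$. We integrate in time and use \eqref{JI}. For $I_k=\int_Sb_k\,\pp(\jj U)$, this gives
\begin{equation}\label{Ik}
I_k(t)-I_k(0)\ge\frac\kappa2\int_0^tD_k-C\ell^{-1}\bar\eps^2-C_\ell\varrho^2 .
\end{equation}

Define the localized momenta and, for $\mathbf a\in\R^N$ with $|\mathbf a|\le g/2$, the localized action by
\[
P_k=\int_S\phi_k\,\pp(\jj U),\qquad\cF_{\mathbf a}=\cE(U)-\sum_{k=1}^N(c_k-a_k)P_k .
\]
With $\tilde c_k=c_k-a_k$, summation by parts gives
\[
\cF_{\mathbf a}=H-\tilde c_1P-\sum_{k=1}^{N-1}(\tilde c_{k+1}-\tilde c_k)I_k,\qquad\tilde c_{k+1}-\tilde c_k\ge g .
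\]
Since $H$ and $P$ are conserved, \eqref{Ik} yields, uniformly in $\mathbf a$,
\begin{equation}\label{Fmono}
\cF_{\mathbf a}(t)+\frac{g\kappa}2\sum_k\int_0^tD_k\le\cF_{\mathbf a}(0)+C\ell^{-1}\bar\eps^2+C_\ell\varrho^2 .
\end{equation}

\emph{Step 3. Refined estimate of $\eps$.} Set $\lambda_k=\cP'(R_k)\eps$, so that $|\lambda|\le C\|\eps\|$. Set also $\mathsf s=\sum_k(\cE-c_k\cP)(Q_k)$. The following expansions are proved in Appendix B.

\begin{lemma}\label{lem:exp}
There are $\kappa_1,C_1>0$, independent of the parameters, such that
\begin{gather*}
P_k=\cP(Q_k)+\lambda_k+O(\|\eps\|^2+\ee),\qquad\cF_0\le\mathsf s+C(\|\eps\|^2+\ee),\\
\cF_0\ge\mathsf s+\kappa_1\|\eps\|^2-C_1|\lambda|^2-C(\ell^{-1}+r)\|\eps\|^2-C\ee .
\end{gather*}
\end{lemma}

Fix $t$ and take the constant vector $\mathbf a=2C_1\lambda(t)$, which is admissible when $\delta_0$ is small. Since $\cF_{\mathbf a}=\cF_0+\sum_ka_kP_k$, Lemma \ref{lem:exp} and \eqref{init} give
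\begin{align*}
\cF_{\mathbf a}(t)-\cF_{\mathbf a}(0)\ge{}&\kappa_1\|\eps(t)\|^2-C_1|\lambda(t)|^2+2C_1\lambda(t)\cdot\big(\lambda(t)-\lambda(0)\big)\\
&-C(\ell^{-1}+r+\bar\eps)\,\bar\eps^2-C\varrho^2 .
\end{align*}
The two terms containing $\lambda$ add up to
\[
C_1|\lambda(t)-\lambda(0)|^2-C_1|\lambda(0)|^2\ge-C\varrho^2 .
\]
Comparing with \eqref{Fmono}, we obtain
\begin{equation}\label{final}
\kappa_1\|\eps(t)\|^2+\frac{g\kappa}2\sum_k\int_0^tD_k\le C(\ell^{-1}+r+\bar\eps)\,\bar\eps^2+C_\ell\varrho^2 .
\end{equation}

\emph{Step 4. Conclusion.} Fix $\ell\ge\ell_0$ so that $C/\ell\le\kappa_1/4$ in \eqref{final}. Fix $A_0$ so large that $T^*>0$ and $A_0^2\ge8C_\ell/\kappa_1$. By \eqref{boot} and \eqref{r}, we can then take $\delta_0$ so small that $C(r+\bar\eps)\le\kappa_1/4$. The supremum of \eqref{final} over $t$ gives
\[
\bar\eps\le\tfrac12A_0\varrho .
\]
Together with $\operatorname{gap}(\mathbf x)\ge L-2$, this strictly improves \eqref{boot}. If $T^*<T$, the Lipschitz function $\mathbf x$ extends to $T^*$, and Lemma \ref{lem:mod2} continues it beyond $T^*$ with \eqref{boot} still valid. This is a contradiction, so $T^*=T$.

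By \eqref{trace}, the $\cX$ norm in \eqref{concl} is at most $C\|\eps(t)\|$. With \eqref{xdot}, this proves \eqref{concl}. Finally, \eqref{final} gives $\int_0^TD_k\le C_\ell\varrho^2$. Since $w_k\ge1/(C\ell)$ for $|x-m_k(t)|\le1$, and $A_\eta$ is bounded, \eqref{decay} follows. This proves Theorem \ref{thm:gen}, and with it Theorem \ref{thm:main}. \qed

\section*{Appendix A}

The logarithmic derivative of $\Omega^2=(1+\beta k^2)k\tanh k$ gives
\[
\frac{k\Omega'}{\Omega}=\frac12\Big(1+\frac{2\beta k^2}{1+\beta k^2}+\frac{2k}{\sinh2k}\Big)=\frac{n_1+n_2}2=a\ge\frac12 .
\]
The phase velocity $\Omega/k$ is positive. It tends to $1$ as $k\to0^+$ and to $\infty$ as $k\to\infty$. Hence $c_*>0$.

Let $\beta\ge1/3$. We claim that $a\ge1$. Since $a$ increases with $\beta$, it suffices to take $\beta=1/3$, in which case the claim reads
\[
(3-k^2)\frac{\sinh2k}{2k}\le3+k^2 .
\]
Write $\frac{\sinh2k}{2k}=\sum_{n\ge0}s_nk^{2n}$ with $s_n=4^n/(2n+1)!$. The left side is
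\[
3+k^2+\sum_{n\ge2}(3s_n-s_{n-1})k^{2n},
\]
and $s_n/s_{n-1}\le1/5$ for $n\ge2$. This proves the claim. It follows that $\Omega/k$ is nondecreasing, so that $\Omega'=a\,\Omega/k\ge1$. As $\Omega'(0^+)=1$, we get $c_*=1$.

\section*{Appendix B}

\begin{proof}[Proof of Lemma \ref{lem:exp}]
By \eqref{tails} and the decay of the waves,
\begin{equation}\tag{B.1}
\big\|\phi_k\,\jj(R-R_k)\big\|_{L^1\cap L^\infty}+\big\|(1-\phi_k)\,\jj R_k\big\|_{L^1\cap L^\infty}\le C\ee .
\end{equation}
Since $\pp$ is quadratic, the expansion of $P_k$ follows at once.

Put $\cL_k=\cL-c_k\pp$, so that $\cF_0=\sum_k\int_S\phi_k\cL_k(\jj U)$. The density $\cL$ is a polynomial of degree two in $\nabla\Phi$, whose coefficients are smooth in $(\eta,\eta_x)$ on the convex set \eqref{hM}. Also, $\jj R$ is bounded. With $q=(\zeta,\zeta_x)$, the remainder in the second order Taylor formula at $\jj R$ is therefore bounded by
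\[
C\big(|q|^3+|q|^2|\nabla\Psi|+|q||\nabla\Psi|^2\big)\le Cr\,|\jj\eps|^2 .
\]
No pointwise bound on $\nabla\Psi$ is needed here.

By (B.1), we may replace $\jj R$ by $\jj R_k$ in the $k$-th term, at the cost $O(\ee)$. Since $\cL_k$ and $D\cL_k$ vanish at the origin, we may also remove $\phi_k$ from the terms of order zero and one, at the same cost. The terms of order one then vanish by \eqref{crit}, and
\[
\cF_0=\mathsf s+\frac12\sum_k\int_S\phi_k\,D^2\cL_k(\jj R_k)(\jj\eps,\jj\eps)+O\big(r\|\eps\|^2+\ee\big).
\]
This gives the upper bound.

For the lower bound, let $\chi_k=\sqrt{\phi_k}$, and let $\eps_k=\eps^{\chi_k}$ be given by Lemma \ref{lem:loc}. Denote by $\cQ_k$ the second variation at $R_k$. Then
\begin{gather*}
\int_S\phi_k\,D^2\cL_k(\jj R_k)(\jj\eps,\jj\eps)=\cQ_k(\eps_k)+O(\ell^{-1}\|\eps\|^2),\\
\sum_k\|\eps_k\|^2\ge(1-C\ell^{-1})\|\eps\|^2 .
\end{gather*}
Since $0\le1-\chi_k\le1-\phi_k$, (B.1), \eqref{orth} and Lemma \ref{lem:loc} give
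\[
\cP'(R_k)\eps_k=\lambda_k+O\big((\ell^{-1}+\ee)\|\eps\|\big),\qquad\int\chi_k\zeta\,\eta_k'=O(\ee\|\eps\|).
\]
We apply \eqref{S} to each $\eps_k$ and sum over $k$. This proves the lower bound.
\end{proof}

\end{document}
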